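# Large dispersed solutions of 2D incompressible elastodynamics: global regularity, uniform top-order energy bounds and scattering

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global regularity, a uniform bound on the highest-order generalized energy, and scattering at top order for two-dimensional incompressible Hookean elastodynamics. The generalized energy, the scaling-critical norm and the strain of the data may all be arbitrarily large. Smallness is required only of the amplitude of each dyadic piece of the free wave generated by the data.

## 1. Introduction

In Lagrangian coordinates $y\in\mathbb R^2$ the system is
$$(\nabla X)^{\top}\Box X=-\nabla p,\qquad \det\nabla X=1,\qquad X=y+Y,\tag{1}$$
where $\Box=\partial_t^2-\Delta$. Data $(Y,\partial_tY)(0)=(Y_0,v_0)$ are *admissible* if $\det\nabla X_0=1$ and $\operatorname{tr}((\nabla X_0)^{-1}\nabla v_0)=0$.

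Let $\partial=(\partial_t,\partial_1,\partial_2)$ and $\Gamma=(\partial,\widetilde\Omega,\widetilde S)$, where $\widetilde\Omega Y=y^\perp\cdot\nabla Y-Y^\perp$ and $\widetilde SY=(t\partial_t+y\cdot\nabla-1)Y$. The generalized energy is
$$\mathcal E_\kappa(t)=\sum_{|\alpha|\le\kappa-1}\|\partial\Gamma^\alpha Y(t)\|_2^2 .$$
With $\Lambda=(\nabla,\ y\cdot\nabla,\ y^\perp\cdot\nabla)$, the space $H^\kappa_\Lambda$ consists of data with $\Lambda^\alpha(Y_0,\nabla Y_0,v_0)\in L^2$ for $|\alpha|\le\kappa-1$. Throughout, $f=(v_0,\nabla Y_0)$.

### Previous results

Lei, Sideris and Zhou [LSZ] proved almost global existence for small data in weighted spaces. Lei [L] proved global existence, allowing the top-order energy to grow. Wang [Wa] gave another proof and described the asymptotics. To my knowledge, the strongest results so far are the following.

* **Cai [C].** If $\kappa\ge7$ and $\mathcal E_\kappa(0)^{1/2}\le\epsilon\le\epsilon_0(\kappa)$, then $\mathcal E_\kappa(t)^{1/2}\le C_\kappa\epsilon$ for all $t$.
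* **Zhang and Zhou [ZZ].** The problem is globally well posed if $f$ is small in the critical Besov space $\dot B^1_{2,1}$. This theorem does not bound $\mathcal E_\kappa$.

Both require a small critical norm, which forces $\nabla X$ to be uniformly close to the identity.

### The new result

Write $f_\lambda$, $\lambda\in2^{\mathbb Z}$, for the Littlewood–Paley pieces of $f$, and set
$$\|f\|_{\dot B^1_{2,1}}=\sum_\lambda\lambda\|f_\lambda\|_2,\qquad \|f\|_{\mathbb A}=(2\pi)^{-2}\|\hat f\|_1,\qquad \|f\|_{\rm disp}=\sup_{\lambda,\ t\in\mathbb R}\|e^{it|D|}f_\lambda\|_\infty .$$
These norms are critical for the scaling, and
$$\|f\|_{\rm disp}\lesssim\|f\|_{\mathbb A}\lesssim\|f\|_{\dot B^1_{2,1}}\lesssim \mathcal E_3(0)^{1/2}.\tag{2}$$

**Theorem 1.** *There is an absolute constant $c_0>0$, and for every $M\ge1$ there are $\eta(M)>0$ and $K(M)$, with the following property. Let $\kappa\ge4$ and let $(Y_0,v_0)\in H^\kappa_\Lambda$ be admissible. Assume $\|f\|_{\rm disp}\le\eta(M)$ and one of the conditions*

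* **(A)** $\|f\|_{\dot B^1_{2,1}}\le M$;
* **(B)** $\|f\|_{\dot H^1}+\|f\|_{\mathbb A}\le M$ *and* $\|\nabla Y_0\|_{\mathbb A}\le c_0$.

*Then:*

1. *The solution of (1) is global, and $|\nabla X|\le K(M)$.*
2. *$\sup_{t\ge0}\mathcal E_\kappa(t)\le C\,\mathcal E_\kappa(0)$, where $C$ depends only on $M$, $\kappa$ and an upper bound for $\mathcal E_\kappa(0)$.*
3. *For each $|\alpha|\le\kappa-1$ there is a finite-energy free wave $Y^\alpha_+$ with $\|\partial(\Gamma^\alpha Y-Y_+^\alpha)(t)\|_2\to0$ as $t\to\infty$. In particular, $\mathcal E_\kappa(t)$ converges.*

*The same holds for unweighted data in $H^\kappa\times H^{\kappa-1}$, with $\Gamma$ replaced by $\partial$.*

By (2), Theorem 1 contains Cai's theorem. It removes the smallness of $\mathcal E_\kappa(0)$, lowers $\kappa$ to $4$, and has a threshold independent of $\kappa$. The following examples show that it also goes beyond the smallness condition of [ZZ].

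*Large critical norm.* Take $Y_0=0$ and $v_0=LR^{-1}\nabla^\perp(\chi(y/R)\cos y_1)$, with $\chi\neq0$ real and $\hat\chi\in C_c^\infty$. For large $R$, the $\dot H^1$ and $\dot B^1_{2,1}$ norms are comparable to $L$, while $\|v_0\|_{\mathbb A}\lesssim L/R$. So (A) applies for every $L$ once $R$ is large.

*Large strain.* Let $\Psi$ be the time-$\delta$ flow of a smooth divergence-free field that is supported in the unit disc and equals $(y_1,-y_2)$ for $|y|\le3/4$. Put $\Psi_j=2^{-j}\Psi(2^j\,\cdot)$, and take $v_0=0$ and $X_0=\Psi_0\circ\dots\circ\Psi_{N-1}$, where $N\delta=\log L$. With $B=\operatorname{diag}(e^\delta,e^{-\delta})$ and $\delta$ small, telescoping gives $Y_0=\sum_{j<N}B^j(\Psi_j-\mathrm{id})$. Hence
$$\nabla X_0(0)=\operatorname{diag}(L,L^{-1}),\qquad \|f\|_{\dot B^1_{2,1}}\lesssim L\log L,\qquad \|f\|_{\rm disp}\lesssim\sup_\lambda\lambda\|f_\lambda\|_2\lesssim L\delta .$$
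So (A) applies for every stretch $L>1$ once $N$ is large.

*No bound on the Besov norm.* Case (B) covers all data that are small in $\dot H^1\cap\mathbb A$. For instance, sum $N$ copies $v_0(2^{10j}y)$ of the first example, with $L=N^{-3/4}$ and $R=N$. The $\dot H^1\cap\mathbb A$ norm tends to zero, while the Besov norm grows like $N^{1/4}$.

The theorem of [ZZ] also covers rough data and higher dimensions, which we do not treat.

### Method

A high-frequency shear wave is polarized in a direction determined by the low-frequency deformation gradient. We project $Y_\lambda$ onto the *unit* vector in that direction. The resulting scalar solves a wave equation with perturbative source, even when $\nabla X$ is far from the identity.

This renormalization is in the spirit of Tao's work on wave maps [T1]. Smallness of dispersion is modelled on Sterbenz and Tataru [ST]. Piecewise free waves are used as in Koch and Tataru [KT] and Candy and Herr [CH]. The null structure of (1) was identified in [L].

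## 2. Preliminaries

Let $P_{\le\lambda}$ have a smooth radial symbol with values in $[0,1]$, equal to $1$ for $|\xi|\le\lambda$ and to $0$ for $|\xi|\ge2\lambda$. Put $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ and $\widetilde P_\lambda=P_{\lambda/2}+P_\lambda+P_{2\lambda}$. A function *has frequency $\lambda$* if its spatial Fourier support lies in $\lambda/4\le|\xi|\le4\lambda$. In mixed norms $L^sL^p$, time comes first. The indices $\rho,\sigma\in\{0,1,2\}$ are raised so that $\Box=\partial^\rho\partial_\rho$.

### Brackets and null forms

Let $\{\phi,\psi\}=\nabla^\perp\phi\cdot\nabla\psi=\operatorname{div}(\psi\nabla^\perp\phi)$. The form $\int\chi\{\phi,\psi\}\,dy$ is totally antisymmetric. For vectors, put
$$\{\phi\cdot\psi\}=\{\phi^1,\psi^1\}+\{\phi^2,\psi^2\},\qquad \{\phi\wedge\psi\}=\{\phi^1,\psi^2\}-\{\phi^2,\psi^1\}.$$
The second form is symmetric, and the constraint reads $\{X\wedge X\}=2$. Write $W=\Box Y$. Differentiating the constraint and taking the curl of (1) gives
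$$\{X\wedge\partial_\rho Y\}=0,\qquad \{X\wedge W\}=-\{\partial^\rho Y\wedge\partial_\rho Y\},\qquad \{X\cdot W\}=0.\tag{3}$$

For $\omega,\omega'\in\mathbb C^3$, let $\mathcal N(\omega,\omega')$ be the list consisting of $\omega^\rho\omega'_\rho$ and all $\omega_\rho\omega'_\sigma-\omega_\sigma\omega'_\rho$. Put $Q(\phi,\psi)=\mathcal N(\partial\phi,\partial\psi)$, with components $Q_0$ and $Q_{\rho\sigma}$. Direct expansion gives
$$\{\partial_\rho\phi,\psi\}=Q_{\rho2}(\partial_1\phi,\psi)-Q_{\rho1}(\partial_2\phi,\psi),\tag{4}$$
$$\partial_\rho\{\phi,\psi\}=\partial_1Q_{\rho2}(\phi,\psi)-\partial_2Q_{\rho1}(\phi,\psi),\tag{5}$$
$$\{\partial^\rho\phi,\partial_\rho\psi\}=Q_0(\partial_1\phi,\partial_2\psi)-Q_0(\partial_2\phi,\partial_1\psi).\tag{6}$$

Define $H(\phi,\psi;\chi)=\sum_{i,j}\partial_i^\perp\phi\,\partial_j^\perp\psi\,\partial_i\partial_j\chi$. Then
$$H(\phi,\psi;\chi)=\{\phi,\{\psi,\chi\}\}+H(\phi,\chi;\psi).\tag{7}$$
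The identity $Q_0(\phi,\psi)\partial_lw=\partial^\rho\phi\,Q_{\rho l}(\psi,w)+\partial_l\psi\,Q_0(\phi,w)$ yields
$$H(\partial^\rho\phi,\partial_\rho\psi;\chi)\,\partial_lw=\sum_j\{\partial^\rho\phi,\partial_j\chi\}Q_{\rho l}(\partial_j^\perp\psi,w)+\sum_i\{\partial_l\psi,\partial_i\chi\}Q_0(\partial_i^\perp\phi,w).$$
By (4), we obtain the pointwise bound
$$|H(\partial^\rho\phi,\partial_\rho\psi;\chi)|\,|\nabla w|\lesssim|Q(\nabla\phi,\nabla\chi)|\,|Q(\nabla\psi,w)|+|Q(\nabla\psi,\nabla\chi)|\,|Q(\nabla\phi,w)|.\tag{8}$$

### Local theory

We use the classical local theory in the following form. Admissible data in $H^\kappa_\Lambda$, $\kappa\ge4$, have a unique maximal solution on $[0,\tau^*)$ such that
$$\Gamma^\alpha Y,\ \partial\Gamma^\alpha Y\in C_tL^2,\qquad \Box\Gamma^\alpha Y\in L^\infty_{t,\rm loc}(L^2\cap\dot H^{-1})\qquad(|\alpha|\le\kappa-1).\tag{9}$$
If $\mathcal E_\kappa$ is bounded on $[0,\tau^*)$, then $\tau^*=\infty$. The unweighted version is identical.

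We recall why this needs no smallness. The map $X_0$ is a proper local diffeomorphism, hence a diffeomorphism. The Eulerian fields $V_\rho=\partial_\rho Y\circ X^{-1}$ are divergence free and solve a symmetric hyperbolic system with a Leray projection, to which the energy method applies ([Ka], [MB, Ch. 3]). The fields $\Gamma$ commute with the projection, and functions with $\kappa-1\ge3$ vector fields in $L^2$ form an algebra.

The Eulerian pressure $-\Delta^{-1}\operatorname{div}\operatorname{div}(V^\rho\otimes V_\rho)$ lies in this algebra. So does its gradient, because $\operatorname{div}V_\rho=0$ lets one place the derivative on the less differentiated factor. For each scalar vector field $Z$ with corresponding $\Gamma$,
$$Z(\phi\circ X)=(Z\phi)\circ X+\Gamma Y\cdot(\nabla\phi)\circ X .$$
This transfers the bounds between the two coordinate systems. Finally, $W=-\operatorname{div}(p\operatorname{cof}\nabla X)$ gives the $\dot H^{-1}$ assertion.

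## 3. A norm for dispersed waves

Fix
$$q=\tfrac{10}7,\qquad\theta=\tfrac1{100},\qquad r=\tfrac2{1-\theta},\qquad\gamma=\tfrac1{20},$$
and put
$$\|\phi\|_{R_\lambda}=\lambda^{1/q}\|\phi\|_{L^qL^2}+\|\phi\|_{L^\infty L^2}.$$
By interpolation, $\|\phi\|_{L^2L^2}\le\lambda^{-1/2}\|\phi\|_{R_\lambda}$.

We use the mixed-norm bilinear cone estimate, which goes back to Wolff [Wo], Tao [T2] and Lee and Vargas [LV]. The version below is [Ca, Theorem 1.10] with zero masses. The *directions* of a half wave $e^{\pm it|D|}\phi_0$ are the vectors $\pm\xi/|\xi|$ with $\xi\in\operatorname{supp}\hat\phi_0$.

**Bilinear estimate.** *Let $1\le q_0,r_0\le2$ and $\frac1{q_0}+\frac3{2r_0}<\frac32$. Let $\phi,\psi$ be half waves of frequencies $\mu\le\nu$, whose directions lie in arcs of length $O(\delta)$ at distance $\sim\delta$. Then*
$$\|\phi\psi\|_{L^{q_0}L^{r_0}}\lesssim\delta^{1-\frac1{r_0}-\frac2{q_0}}\mu^{2-\frac2{r_0}-\frac1{q_0}}(\nu/\mu)^{\frac1{q_0}-\frac12}\|\phi(0)\|_2\|\psi(0)\|_2.\tag{10}$$

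For a free wave $v$, put $\|v\|_{\rm en}=\|\partial v(0)\|_2$. A *step wave* of frequency $\lambda$ is a finite sum $v=\sum1_{I_j}(t)v_j$, with disjoint intervals $I_j$ and complex free waves $v_j$ of frequency $\lambda$. We set $\partial v=\sum1_{I_j}\partial v_j$ and $\|v\|_{\rm en}^2=\sum\|v_j\|_{\rm en}^2$.

Consider two kinds of $\mathbb C^3$-valued functions on $\mathbb R^{1+2}$.

* A *wave atom* is $h\,\partial v$, where $h$ is a measurable scalar with $|h|\le1$, and $v$ is a step wave of frequency $\lambda$ with $\|v\|_{\rm en}^{1-\theta}(\lambda^{-1}\|\partial v\|_\infty)^\theta\le1$.
* A *remainder atom* satisfies $\|\omega\|_{L^sL^p}\le\lambda^{1-2/p-1/s}$ for $(s,p)=(q,2),(q,\infty),(\infty,r),(\infty,\infty)$.

Let $\|\cdot\|_\lambda$ be the norm whose unit ball is the closed convex hull of these atoms in $L^1_{\rm loc}$. It is translation invariant, obeys Minkowski's integral inequality, and satisfies $\|h\omega\|_\lambda\le\|h\|_\infty\|\omega\|_\lambda$. For the gradient of a vector or matrix, we sum over its entries.

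**Lemma 2.**

(a) *$\|\omega\|_{L^\infty L^p}\lesssim\lambda^{1-2/p}\|\omega\|_\lambda$ for $r\le p\le\infty$.*

(b) *$\|\partial v\|_\lambda\lesssim\|v\|_{\rm en}$ for step waves of frequency $\lambda$. If $\omega$ has Fourier support in $|\xi|\lesssim\lambda$, then $\|\omega\|_\lambda\lesssim\|\omega\|_{R_\lambda}$.*

(c) *If $\mu,\nu\lesssim\lambda$, then $\|\mathcal N(\omega,\omega')\|_{R_\lambda}\lesssim\lambda(\mu\nu/\lambda^2)^\gamma\|\omega\|_\mu\|\omega'\|_\nu$.*

(d) *If $\psi$ has frequency $\nu\sim\lambda$ and $\mu\le\lambda$, then*
$$\|P_\mu\{\phi,\psi\}\|_{L^2L^2}\lesssim\mu^{1/2}(\mu/\lambda)^\gamma\|\partial\phi\|_\lambda\|\partial\psi\|_\nu .$$

*Proof.* By convexity and Fatou's lemma, it suffices to prove (a) and (c) for atoms. Parts (a) and (b) follow from the Bernstein and Hölder inequalities.

For (c), assume $\mu\le\nu$. Part (a) with $p=4$ bounds the $L^\infty L^2$ norm by $(\mu\nu)^{1/2}$. Since $1-1/q=3/10\ge2\gamma$, it remains to prove
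$$\|\mathcal N(\omega,\omega')\|_{L^qL^2}\lesssim\nu^{3/10}(\mu/\nu)^\gamma.\tag{11}$$
If $\omega$ is a remainder atom, Hölder's inequality in $L^qL^{2/\theta}\times L^\infty L^r$ gives $\mu^{3/10-\theta}\nu^\theta$. If $\omega'$ is one, $L^\infty L^\infty\times L^qL^2$ gives $\mu\nu^{-7/10}$. Both bounds suffice.

For two wave atoms, take $q_0=(1-\theta)q$ and $r_0=2(1-\theta)$. These are allowed in (10), and $2-\frac1{r_0}-\frac2{q_0}>0$.

First consider half waves $\phi,\psi$ as in (10). There is one null vector $n$ such that $\partial\phi-n\,\partial_t\phi$ and $\partial\psi-n\,\partial_t\psi$ have $L^2$ norms $O(\delta)\|\phi\|_{\rm en}$ and $O(\delta)\|\psi\|_{\rm en}$. These differences are half waves with the same supports. Since $\mathcal N(n,n)=0$, the null form gains a factor $\delta$ over (10). A Whitney decomposition of the pairs of directions, followed by Cauchy–Schwarz and summation in $\delta$, gives for free waves
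$$\|Q(v,v')\|_{L^{q_0}L^{r_0}}\lesssim\mu^{2-\frac2{r_0}-\frac1{q_0}}(\nu/\mu)^{\frac1{q_0}-\frac12}\|v\|_{\rm en}\|v'\|_{\rm en}.$$
This extends to step waves, because $|Q(v,v')|\le\mathbb E\,|Q(\sum\pm v_j,\sum\pm v'_k)|$ with independent random signs. Now use
$$\|Q\|_{L^qL^2}\le\|Q\|_{L^{q_0}L^{r_0}}^{1-\theta}\|Q\|_\infty^\theta .$$
For wave atoms the result is $O(\mu^{0.085}\nu^{0.215})$, which proves (11).

For (d), normalize both norms to $1$. The divergence form of the bracket, part (a), and Bernstein's inequality from $L^{r/2}$ give
$$\|P_\mu\{\phi,\psi\}\|_{L^\infty L^2}\lesssim\lambda(\mu/\lambda)^{2-2\theta}.$$
By (c), the $L^qL^2$ norm is $O(\lambda^{3/10})$. Interpolate with weights $2/7$ and $5/7$, and note that $\frac27(2-2\theta)>\frac12+\gamma$. ∎

**Lemma 3.** *Let $I=[0,\tau]$ or $[0,\infty)$, and let $F\in L^1_{\rm loc}(I;L^2)$ have frequency $\lambda$. Suppose that*
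$$\Big|\iint_{I\times\mathbb R^2}Fv\Big|\le\lambda^{-1}\mathcal V\|v\|_{\rm en}$$
*for all step waves $v$ of frequency $\lambda$ with bounded time support. Then the solution of $\Box w=F$ with zero data satisfies*
$$\|1_I\partial w\|_\lambda+\|1_I\partial w\|_{L^\infty L^2}\lesssim\mathcal V .$$
*If $I=[0,\infty)$, then $w$ is asymptotic in energy to a free wave.*

*Proof.* Let $w^s$ be the free wave with the Cauchy data of $w$ at time $s$. For a free wave $\varphi$,
$$\langle w^{s'}-w^s,\varphi\rangle_{\rm en}=\int_s^{s'}\!\!\int F\,\partial_t\bar\varphi .$$
By duality, $\sum_j\|w^{s_{j+1}}-w^{s_j}\|_{\rm en}^2\lesssim\mathcal V^2$ for every increasing sequence $s_j$. This gives the energy bound and the limit at infinity.

Following [KT], stop each time $w^s$ has moved by $2^{-n}\mathcal V$. This produces a step wave $w_n$ with $O(4^n)$ steps and $\|\partial(w-w_n)\|_{L^\infty L^2}\le2^{-n}\mathcal V$. Hence
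$$\|w_0\|_{\rm en}+\|w_{n+1}-w_n\|_{\rm en}\lesssim\mathcal V,\qquad\lambda^{-1}\|\partial(w_{n+1}-w_n)\|_\infty\lesssim2^{-n}\mathcal V .$$
Thus $\|\partial(w_{n+1}-w_n)\|_\lambda\lesssim2^{-n\theta}\mathcal V$, which is summable. ∎

## 4. Set-up for the nonlinear estimates

Fix $I=[0,\tau]$ with $\tau<\tau^*$. All space-time norms are taken over $I$, with functions extended by zero after differentiation.

### Treating all vector fields at once

We replace $Y$ by the polynomial
$$\sum_{|\alpha|<\kappa}\frac{z^\alpha}{\alpha!}\Gamma^\alpha Y$$
in formal variables $z$, computing modulo terms of degree $\ge\kappa$. This is the Taylor polynomial of the orbit of $Y$ under translations, rotations $Y\mapsto R^{-1}Y(t,Ry)$ and scalings $Y\mapsto s^{-1}Y(st,sy)$. These are symmetries, so (3) still holds, by the Leibniz rule. Smooth functions of such polynomials are defined by Taylor expansion about the constant term.

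The norm of $\sum z^\alpha\phi_\alpha$ means the majorant $\sum z^\alpha\|\phi_\alpha\|$. Inequalities between majorants are understood coefficient by coefficient. Every multilinear estimate then holds verbatim for majorants, with the same constant. We write $c^{(j)}$ for the sum of the coefficients of degree $j$. On a first reading one may set $z=0$.

Define
$$\tilde a_\lambda=\|\partial Y_\lambda\|_\lambda+\lambda^{-1/2}\|W_\lambda\|_{L^2L^2},\qquad a_\lambda=\sum_\nu\min(\lambda/\nu,\nu/\lambda)^3\,\tilde a_\nu,$$
$$b_\lambda=\sum_{\mu\le\lambda}(\mu/\lambda)^\gamma\mu a_\mu,\qquad g_\lambda=\sum_{\mu\le\lambda}\mu\,(a_\mu-a_\mu^{(0)}).$$
By (9) and Lemma 3, every coefficient of $a_\lambda$ is in $\ell^2$. Since $\Gamma$ includes $\nabla$,
$$\lambda\tilde a_\lambda^{(j)}\lesssim_\kappa\tilde a_\lambda^{(j+1)}\qquad(j\le\kappa-2).\tag{12}$$

Our bootstrap hypothesis concerns only the constant terms:
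$$|\nabla X^{(0)}|\le K\ \text{ on }I,\qquad\sup_\lambda\lambda\tilde a^{(0)}_\lambda\le\varepsilon\ll1.\tag{H}$$
It implies $\lambda a_\lambda^{(0)}+b_\lambda^{(0)}\lesssim\varepsilon$.

In place of a generic constant we use $\Phi_\lambda=\sum_{j\ge0}C_jg_\lambda^j$. The $C_j\ge0$ depend only on $j$ and $K$, not on $\kappa$, and may change from line to line. The generic error is
$$E_\lambda=\sum_{\nu\ge\lambda}(\lambda/\nu)^\gamma\,\Phi_\nu a_\nu b_\nu .$$
Each of $a,b,g,\Phi,E$ takes comparable values at comparable frequencies, and $g_\lambda$ increases with $\lambda$. Thus, with the convention on $C_j$,
$$\lambda a_\lambda\le b_\lambda\le\Phi_\lambda,\qquad\Phi_\lambda a_\lambda b_\lambda\le E_\lambda,\qquad\sum_{\nu\gtrsim\lambda}(\lambda/\nu)^{1/6}\Phi_\nu E_\nu\le E_\lambda.\tag{13}$$

### The low-frequency background

Fix $\lambda$, and write
$$\psi^{\rm lo}=P_{\le\lambda/32}\psi,\qquad\psi^{\rm hi}=\psi-\psi^{\rm lo},\qquad\psi_\sim=\sum_{\lambda/4\le\nu\le4\lambda}\psi_\nu .$$
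Put $A=y+Y^{\rm lo}$ and $G=\nabla A$. Lemma 2 gives
$$\|\partial G\|_{L^\infty L^p}\lesssim\lambda^{1-2/p}b_\lambda\quad(3\le p\le\infty),\qquad\|\nabla W^{\rm lo}\|_{L^2L^2}\lesssim\lambda^{1/2}b_\lambda,\tag{14}$$
$$\|Q(G,\psi)\|_{R_\lambda}\lesssim\lambda b_\lambda\|\partial\psi\|_\nu\quad(\nu\sim\lambda),\qquad\|Q(G,G)\|_{R_\lambda}\lesssim\lambda b_\lambda^2.\tag{15}$$
These bounds also hold for spatial translates of the factors.

The matrix $G^{(0)}$ is uniformly invertible. Indeed, at $z=0$, if $k$ is the kernel of $P_{\le\lambda/32}$, then
$$1-\det G(y)=\int k(w)\det\big(\nabla X(y-w)-G(y)\big)\,dw=O(\varepsilon^2).$$
The identity holds because $\det$ is a quadratic form. The bound follows from $\|\nabla Y^{\rm hi}\|_3\lesssim\varepsilon\lambda^{-2/3}$ and $|\nabla G|\lesssim\varepsilon\lambda$. Hence $G^{(0)}$ takes values in the compact set
$$\mathcal K=\{B:\ |B|\le CK,\ \det B\ge1/2\}.$$
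For any $h$ smooth near $\mathcal K$, Taylor expansion gives $\|h(G)\|_\infty\le\Phi_\lambda$.

Let $m(B,\xi)$ be smooth for $\det B>0$, $\xi\ne0$, and homogeneous of degree $j$ in $\xi$. Define
$$m(G,D)\phi(y)=(2\pi)^{-2}\int e^{iy\cdot\xi}m(G(t,y),\xi)\hat\phi(\xi)\,d\xi .$$
A Fourier series in $\arg\xi$ gives
$$m(G,D)\widetilde P_\lambda=\lambda^j\sum_{n\in\mathbb Z}h_n(G)T_n.\tag{16}$$
The $h_n$, cut off outside a neighbourhood of $\mathcal K$, decay rapidly in every $C^k$ norm. Each $T_n$ has kernel $\lambda^2k_n(\lambda\,\cdot)$, where the Schwartz seminorms of $k_n$ grow polynomially in $n$. All sums over $n$ below therefore converge. We suppress them and write $\lambda^jh(G)T$.

Let $*$ denote $\cdot$ or $\wedge$, and now let $k$ be the kernel of $TP_\lambda$. Considering Fourier supports gives
$$\{A*T\psi_\lambda\}=TP_\lambda\{X*\psi\}+\mathcal C(\psi)-TP_\lambda\{Y_\sim*\psi^{\rm lo}\}-TP_\lambda\{Y^{\rm hi}*\psi^{\rm hi}\},\tag{17}$$
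where the commutator is
$$\mathcal C(\psi)=\int_0^1\!\!\int k(w)\,\{G(\cdot-sw)w*\psi_\sim(\cdot-w)\}\,dw\,ds .$$
Here $\int|w||k(w)|\,dw\lesssim\lambda^{-1}$. Only frequencies $\nu\sim\nu'\gtrsim\lambda$ contribute to the last term of (17).

**Lemma 4.** *If $\psi$ has frequency $\lambda$ (step waves are allowed), then*
$$\|\psi\,\partial(h(G))\|_\lambda+\|\psi\,\partial(h(G))\|_{L^\infty L^2}\le\Phi_\lambda b_\lambda\|\partial\psi\|_\lambda .$$

*Proof.* By the chain rule, it suffices to estimate $\psi\,\partial G$. The second norm is bounded by Hölder's inequality in $L^4\times L^4$. For the first, write $\psi=\sum_l\partial_l\psi_l$ with $\psi_l=\Delta^{-1}\partial_l\psi$. Then $\|\partial\psi_l\|_\lambda\lesssim\lambda^{-1}\|\partial\psi\|_\lambda$, and
$$\psi\,\partial_\rho G=\sum_l\big(\partial_lG\,\partial_\rho\psi_l+Q_{\rho l}(G,\psi_l)\big).$$
Apply (14) to the first term. Apply (15) and Lemma 2(b) to the second. ∎

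## 5. The nonlinear estimates

We assume (H) throughout this section.

### Two elliptic estimates

**Lemma 5.** $\|\{A\wedge T\partial Y_\lambda\}\|_{R_\lambda}\le\lambda E_\lambda$.

*Proof.* Use (17) with $\psi=\partial_\rho Y$. The first term vanishes by (3). The next two are $O(\lambda a_\lambda b_\lambda)$, by (4) and (15). For the last term, note that
$$\{Y^{\rm hi}\wedge\partial_\rho Y^{\rm hi}\}=\tfrac12\partial_\rho\{Y^{\rm hi}\wedge Y^{\rm hi}\}.$$
By (5), its contribution is at most
$$C\lambda\sum_{\nu\sim\nu'\gtrsim\lambda}\|P_\lambda Q(Y_\nu,Y_{\nu'})\|_{R_\lambda}\lesssim\lambda\sum_{\nu\gtrsim\lambda}(\lambda/\nu)^{1/3}\nu a_\nu^2\le\lambda E_\lambda .$$
Here the $L^qL^2$ norm is bounded by Lemma 2(c). The $L^\infty L^2$ norm is bounded by Bernstein's inequality from $L^{3/2}$ and Lemma 2(a). ∎

**Lemma 6.** $\|W_\lambda\|_{L^2L^2}\le\lambda^{1/2}E_\lambda$.

*Proof.* For a matrix $B$ with columns $B_1,B_2$, put $\ell_B(\xi)=\xi_2B_1-\xi_1B_2$. Then $\{A,e^{iy\cdot\xi}\}=i\ell_G(\xi)e^{iy\cdot\xi}$. The identity
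$$|\ell|^2W=\ell(\ell\cdot W)+\ell^\perp(\ell\wedge W)$$
expresses $W_\lambda$ as a sum of terms $\lambda^{-1}h(G)\{A*TW_\lambda\}$. It therefore suffices to bound each term of (17), with $\psi=W$, by $\lambda^{3/2}E_\lambda$ in $L^2L^2$.

By (14), the two middle terms are $O(\lambda^{3/2}a_\lambda b_\lambda)$. For the last term, the divergence form and Bernstein's inequality from $L^{6/5}$ give
$$\lambda^{5/3}\sum_{\nu\sim\nu'\gtrsim\lambda}\|\nabla Y_\nu\|_{L^\infty L^3}\|W_{\nu'}\|_{L^2L^2}\lesssim\lambda^{3/2}\sum_{\nu\gtrsim\lambda}(\lambda/\nu)^{1/6}\nu a_\nu^2 .$$

By (3), it remains to estimate $P_\lambda\{\partial^\rho Y\wedge\partial_\rho Y\}$. The low-low part vanishes. The low-high part is $O(\lambda^{3/2}a_\lambda b_\lambda)$, by (6) and (15).

For the high-high part, fix $\nu\sim\nu'\gtrsim\lambda$, and let $A',G'$ be the background at frequency $\nu$. Put $\phi=\partial^\rho Y_\nu$ and $\psi=\partial_\rho Y_{\nu'}$, with $\rho$ summed in products. Then
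$$\|\{A'\wedge\phi\}\|_{L^2L^2}+\|\{A'\wedge\psi\}\|_{L^2L^2}\le\nu^{1/2}E_\nu .$$
This follows from Lemma 5, since changing the background from $\nu'$ to $\nu$ costs $O(\nu^{3/2}a_\nu^2)$ by (4) and Lemma 2(c).

Let $\chi$ have frequency $\lambda$, with $\|\chi\|_{L^2L^2}=1$. Then $\|\nabla\chi\|_{L^2L^6}\lesssim\lambda^{5/3}$. Write $\nabla\chi=\sum_k\chi_k\nabla A'^k$, which is possible because $G'$ is invertible. Antisymmetry and expansion give
$$\begin{aligned}\int\chi\{\phi\wedge\psi\}&=\sum_k\int\chi_k\big(\phi^1\{\psi^2,A'^k\}-\phi^2\{\psi^1,A'^k\}\big)\\&=\sum_k\int\chi_k\big(\{A'\wedge(\psi^k\phi)\}-\phi^k\{A'\wedge\psi\}-\psi^k\{A'\wedge\phi\}\big).\end{aligned}$$
The entries of $\psi^k\phi$ are null forms $Q_0(Y_\nu,Y_{\nu'})$, with $L^2L^2$ norm $O(\nu^{1/2}a_\nu^2)$. Move the bracket in that term onto $\chi_k$, and use
$$\|\{A',\chi_k\}\|_{L^2L^2}\le\Phi_\nu\big(\lambda^2+\|\nabla G'\|_{L^\infty L^3}\lambda^{5/3}\big)\le\Phi_\nu\lambda^{5/3}\nu^{1/3}.$$
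Estimate the other two terms in $L^2L^6\times L^\infty L^3\times L^2L^2$. The total is at most
$$\lambda^{3/2}(\lambda/\nu)^{1/6}\Phi_\nu\,\nu a_\nu\,(a_\nu+E_\nu).$$
Sum using (13). ∎

### The renormalized unknown

Define the unit polarization vector and the scalar unknown by
$$e(B,\xi)=\frac{\ell_B(\xi)}{|\ell_B(\xi)|},\qquad u=e(G,D)\cdot Y_\lambda,\qquad U_\lambda=\widetilde P_\lambda u .$$

**Lemma 7.** *The difference $\partial Y_\lambda-e(G,D)\partial U_\lambda$ is bounded by $E_\lambda$, both in $\|\cdot\|_\lambda$ and in $L^\infty L^2$.*

*Proof.* Write $e(G,D)\widetilde P_\lambda=h(G)T$, and use $h_1,T_1$ for a second copy of this expansion. Since $e\otimes e+e^\perp\otimes e^\perp$ is the identity, the difference equals
$$(e^\perp\otimes e^\perp)(G,D)\partial Y_\lambda+h(G)\Big([h_1(G),T]\cdot T_1\partial Y_\lambda-T\big(\partial(h_1(G))\cdot T_1Y_\lambda\big)\Big).\tag{18}$$
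The first term has the form $\lambda^{-1}h(G)\{A\wedge T\partial Y_\lambda\}$, so Lemmas 5 and 2(b) apply. The last term is covered by Lemma 4.

If $k$ is the kernel of $T$, the commutator equals
$$\int k(w)\big(h_1(G(y))-h_1(G(y-w))\big)\cdot T_1\partial Y_\lambda(y-w)\,dw .$$
By (14) with $p=\infty$ and $p=4$ respectively, its two norms are at most $\Phi_\lambda b_\lambda a_\lambda$. ∎

**Lemma 8.** *If $v$ is a step wave of frequency $\lambda$ with $\|v\|_{\rm en}\le1$, then $|\iint_{I\times\mathbb R^2}v\,\Box u|\le\lambda^{-1}E_\lambda$.*

*Proof.* Regard $e$ as the function $\ell/|\ell|$ of $\ell=\ell_G(\xi)$. Its first derivative satisfies
$$(e'(\ell)\dot\ell)\cdot Y=|\ell|^{-3}(\ell\wedge\dot\ell)(\ell\wedge Y),$$
and $e''$ is homogeneous of degree $-2$. Also, $\ell_G$ is linear in $G$, and $\Box G=\nabla W^{\rm lo}$. The Leibniz rule and (16) therefore express $\Box u$ as a sum of terms of four types:
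$$\begin{aligned}F_1&=\lambda^{-1}h(G)\{A\cdot TW_\lambda\},\\ F_2&=\lambda^{-1}h(G)\,\nabla W^{\rm lo}\,\{A\wedge TY_\lambda\},\\ F_3&=\lambda^{-2}h(G)\,H(\partial^\rho A^i,\partial_\rho A^j;TY^k_\lambda),\\ F_4&=\lambda^{-2}h(G)\big(H(\partial^\rho A^i,A^1;T\partial_\rho Y^2_\lambda)-H(\partial^\rho A^i,A^2;T\partial_\rho Y^1_\lambda)\big).\end{aligned}$$
In $F_1$ both derivatives fall on $Y_\lambda$. In $F_2$ and $F_3$ both fall on the symbol. The cross term is $F_4$.

Put $V=h(G)v$, and let $V'$ be the transpose of $TP_\lambda$ applied to $V$. By Lemma 4,
$$\|\partial V\|_\lambda+\|\partial V'\|_\lambda\le\Phi_\lambda .$$
We shall integrate by parts only in space.

*The term $F_1$.* Use (17) and $\{X\cdot W\}=0$, and in each remaining term move the bracket off $W$.

* By (15), the commutator contributes at most
$$C\lambda^{-2}\|W_\sim\|_{L^2L^2}\sup_w\|\{V,G(\cdot-w)\}\|_{L^2L^2}\le\lambda^{-1}\Phi_\lambda a_\lambda b_\lambda .$$
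* By Lemma 2(d), the term with $W^{\rm lo}$ contributes at most
$$C\lambda^{-1}\sum_{\mu\le\lambda/32}\|W_\mu\|_{L^2L^2}\|\widetilde P_\mu\{V',Y_\sim\}\|_{L^2L^2}\le\lambda^{-1}\Phi_\lambda a_\lambda\sum_{\mu\le\lambda}(\mu/\lambda)^\gamma\mu a_\mu .$$
* By Lemma 2(c), the high-high term contributes at most
$$C\lambda^{-1}\sum_{\nu\sim\nu'\gtrsim\lambda}\|W_{\nu'}\|_{L^2L^2}\|\{V',Y_\nu\}\|_{L^2L^2}\le\lambda^{-1}\Phi_\lambda\sum_{\nu\gtrsim\lambda}(\lambda/\nu)^\gamma\nu a_\nu^2 .$$

Each of these is at most $\lambda^{-1}E_\lambda$.

*The term $F_2$.* Writing $Y_\lambda=\sum_l\Delta^{-1}\partial_l\partial_lY_\lambda$, Lemma 5 gives $\|\{A\wedge TY_\lambda\}\|_{L^2L^2}\le\lambda^{-1/2}E_\lambda$. Together with (14) and $\|v\|_\infty\lesssim1$, this bounds the contribution by $\lambda^{-1}\Phi_\lambda b_\lambda E_\lambda$.

*The term $F_3$.* Write $v=\sum_l\partial_lw_l$ with $w_l=\Delta^{-1}\partial_lv$, so that $\|\partial w_l\|_\lambda\lesssim\lambda^{-1}$. By (8) and (15), the contribution is at most
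$$\lambda^{-2}\Phi_\lambda\sum_l\|Q(G,\nabla TY_\lambda)\|_{L^2L^2}\|Q(G,w_l)\|_{L^2L^2}\le\lambda^{-1}\Phi_\lambda a_\lambda b_\lambda^2 .$$

*The term $F_4$.* By (7), $F_4$ is a sum of terms
$$\lambda^{-2}h(G)\{\partial^\rho A^i,\{A\wedge T\partial_\rho Y_\lambda\}\}\qquad\text{and}\qquad\lambda^{-2}h(G)H(\partial^\rho A^i,\partial_\rho TY^k_\lambda;A^j).$$
In the first, move the outer bracket onto $V$. By (4), (15) and Lemma 5, its contribution is at most
$$\lambda^{-2}\cdot\lambda^{1/2}\Phi_\lambda b_\lambda\cdot\lambda^{1/2}E_\lambda .$$
For the second, (8) produces the product already estimated for $F_3$, together with $|Q(G,G)|\,|Q(\nabla TY_\lambda,w_l)|$. By (15) and Lemma 2(c), this product also has integral $O(\lambda a_\lambda b_\lambda^2)$.

The lemma now follows from (13). ∎

### The main inequality

Let $U^0_\lambda$ be the free wave with the initial data of $U_\lambda$, and put $d_\lambda=\|\partial U_\lambda^0\|_\lambda$. Lemmas 3, 7 and 8 give
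$$\|\partial Y_\lambda-e(G,D)\partial U^0_\lambda\|_\lambda+\|\partial Y_\lambda-e(G,D)\partial U^0_\lambda\|_{L^\infty L^2}\le E_\lambda.\tag{19}$$
Combining this with Lemma 6, we obtain
$$\tilde a_\lambda\le\Phi_\lambda d_\lambda+E_\lambda,\qquad\|\partial Y_\lambda\|_{L^\infty L^2}\le\Phi_\lambda\|U_\lambda^0\|_{\rm en}+E_\lambda.\tag{20}$$

## 6. The renormalized data

Put $a_\lambda^*=\|\partial Y_\lambda(0)\|_2$, and define $g^*_\lambda,\Phi^*_\lambda$ from $a^*$ as $g_\lambda,\Phi_\lambda$ were defined from $a$. We have
$$\partial u=h(G)\cdot T\partial Y_\lambda+\partial(h(G))\cdot TY_\lambda.\tag{21}$$
At $t=0$, Bernstein's inequality then gives
$$d_\lambda\lesssim\|U^0_\lambda\|_{\rm en}\le\Phi^*_\lambda a^*_\lambda.\tag{22}$$

The next lemma shows that renormalization preserves small dispersion.

**Lemma 9.** *Assume (H), (A) or (B), and $\|f\|_{\rm disp}\le\eta\le1$. At $z=0$, with constants depending only on $M$,*
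$$\sum_\lambda\sup_t\|\partial U^0_\lambda(t)\|_{\mathbb A}\le K_0(M),\qquad\|\lambda d_\lambda\|_{\ell^2}\lesssim_M\eta^{\theta/4}.$$

*Proof.* In both cases $\|f\|_{\dot H^1}+\|f\|_{\mathbb A}\lesssim M$. In particular $|G(0)|\lesssim M$, so at $t=0$ we may use (16) with constants depending only on $M$. Thus $\|U_\lambda^0\|_{\rm en}\lesssim_M\|f_\lambda\|_2$. In case (A), the first assertion follows by Cauchy–Schwarz.

In case (B), expand
$$e(B,\xi)=\sum_\beta(B-\mathrm{Id})^\beta m_\beta(\xi),\qquad|m_\beta|\le C^{1+|\beta|}.$$
The space $\mathbb A$ is an algebra on which bounded multipliers act. Moreover, $\|G(0)-\mathrm{Id}\|_{\mathbb A}\le c_0$ and $\|\partial G(0)\|_{\mathbb A}\lesssim\lambda M$. For small $c_0$, it follows that $\|\partial U_\lambda(0)\|_{\mathbb A}\lesssim M\|f_\lambda\|_{\mathbb A}$. The free evolution is bounded on $\mathbb A$, so the first assertion holds in this case too.

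We claim that
$$\|\partial U^0_\lambda\|_{L^\infty L^\infty}\lesssim_M\eta^{1/2}.\tag{23}$$
Given (23), the first assertion bounds the $\ell^2$ norm of its left side by $C_M\eta^{1/4}$. The second assertion then follows from
$$\lambda d_\lambda\le(\lambda\|U^0_\lambda\|_{\rm en})^{1-\theta}\|\partial U^0_\lambda\|_\infty^\theta$$
and Hölder's inequality.

To prove (23), it suffices to bound $e^{it|D|}\widetilde P_\lambda\partial u(0)$ for all real $t$. Since $\|f_\mu\|_4\lesssim(M\eta/\mu)^{1/2}$, the second term of (21) has $L^2$ norm $O_M(\eta/\lambda)$. By Bernstein's inequality it contributes $O_M(\eta)$.

For the first term, fix $(t,y_0)$ and put $R=|t|+\lambda^{-1}$. Let $k(y)$ be the kernel of $e^{it|D|}\widetilde P_\lambda$ evaluated at $y_0-y$. Stationary phase gives
$$|k(y)|\lesssim\lambda^2(\lambda R)^{-1/2}\big(1+\lambda\big||y-y_0|-|t|\big|\big)^{-10}.$$
Freeze the coefficient at the constant matrix
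$$B=\mathrm{Id}+\sum_{\mu\le\min(1/R,\ \lambda/32)}P_\mu\nabla Y_0(y_0).$$
The contribution of $h(B)\cdot Tf_\lambda$ is $O_M(\eta)$, by the hypothesis on $f$. Since $h$ is Lipschitz, the remainder is at most $C_M\lambda^{-1}\|k\,(G(0)-B)\|_2$.

For $\mu\le1/R$, use $|f_\mu(y)-f_\mu(y_0)|\lesssim\eta\mu|y-y_0|$. These frequencies contribute $O(\lambda\eta)$ in total to $\|k\,(G(0)-B)\|_2$.

For $1/R<\mu\le\lambda$, tile the plane by squares $S$ of side $1/\mu$. Then
$$\int_S|k|^2\lesssim\frac{\lambda^2}{\mu R},\qquad\sum_S\sup_S|f_\mu|^2\lesssim\mu^2\|f_\mu\|_2^2\lesssim M^2 .$$
Hence $\|kf_\mu\|_2\lesssim\lambda\min\big(\eta,M(\mu R)^{-1/2}\big)$. The sum over these $\mu$ is $O(\lambda\sqrt{M\eta})$, which proves (23). ∎

## 7. Proof of Theorem 1

### Step 1. Closing the bootstrap

In this step $z=0$. Choose $K$ to be a large multiple of $M+K_0(M)$. Then choose $\varepsilon$ small depending on $K$, and finally $\eta$ small.

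Under (H), the first inequality in (20) and Lemma 9 give
$$\|\lambda a_\lambda\|_{\ell^2}\le C_{K,M}\eta^{\theta/4}+C_K\varepsilon\|\lambda a_\lambda\|_{\ell^2}.$$
The left side is finite by (12), so
$$\|\lambda a_\lambda\|_{\ell^2}\le2C_{K,M}\eta^{\theta/4}.\tag{24}$$

Because $|e|=1$, we have $|e(G,D)\phi|\le\|\phi\|_{\mathbb A}$, *with no dependence on $K$*. Therefore (19), Lemma 2(a) and Lemma 9 yield
$$|\nabla Y|\le CK_0(M)+C\sum_\lambda\lambda E_\lambda\le CK_0(M)+C_K\|\lambda a_\lambda\|_{\ell^2}^2 .$$
For small $\eta$, this gives $|\nabla X|\le K/2$.

It remains to start and continue (H). Let $J=[\tau,\tau']$. Using remainder atoms, Bernstein's inequality and (9), the quantity $\tilde a_\lambda$ computed on $J$ satisfies
$$\lambda\tilde a_\lambda(J)\le C\lambda^{1-\theta}\|\partial Y_\lambda(\tau)\|_r+o(1)\qquad\text{as }|J|\to0 .$$
This is uniform in $\lambda$, and uniform for $J$ in a compact subset of $[0,\tau^*)$.

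For $\tau=0$, the first term is $O(M^{1-\theta}\eta^\theta)$. If (H) holds on $[0,\tau]$, it is $O_{K,M}(\eta^{\theta/4})$ by (24). Since $\tilde a_\lambda$ is subadditive in the interval, (H) holds initially and extends by steps of locally uniform length. Hence it holds for every $\tau<\tau^*$.

### Step 2. The generalized energies

Write $\|c\|_{[s]}=\|\lambda^sc_\lambda\|_{\ell^2}$. For $m\in\frac12\mathbb Z$ with $-\frac12\le m\le\kappa-1$, put
$$N_m=\mathcal E_\kappa(0)^{1/2}+\sum_{\substack{j\ge0,\ s\in\{0,1/2\}\\ j+s\le m}}\|a^{(j)}\|_{[s]} .$$
These quantities are finite. By (12),
$$\|a^{(j)}\|_{[s]}+\|a^{*(j)}\|_{[s]}\lesssim_\kappa N_{j+s}\qquad\big(s\in\{0,\tfrac12,1,\tfrac32\},\ j+s\le\kappa-1\big).\tag{25}$$

Fix $m=j+s$ with $s\in\{0,\frac12\}$, and put $N=N_{m-1/2}$. Use (22), the bound $b^{(i)}\le g^{(i)}$ for $i\ge1$, and
$$\lambda a_\lambda^{(0)}+b_\lambda^{(0)}+\lambda d_\lambda^{(0)}\lesssim\varepsilon .$$
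They show that the degree-$j$ part of $\Phi_\lambda d_\lambda+\Phi_\lambda a_\lambda b_\lambda$ is at most
$$C_K\varepsilon\big(a^{(j)}_\lambda+\lambda^{-1}g^{(j)}_\lambda\big)+C_{K,M}\big(a^{*(j)}_\lambda+\lambda^{-1}g_\lambda^{*(j)}\big)+C_{K,M,\kappa}\sum a^{(j_0)}_\lambda g_\lambda^{(j_1)}\cdots g_\lambda^{(j_n)}.\tag{26}$$
In the last sum, any factor may carry a star. The indices satisfy $j_0+\dots+j_n=j$, all $j_i\le j-1$, and $j_1,\dots,j_n\ge1$. The first constant involves only $C_0$ and $C_1$, so it is independent of $\kappa$.

To estimate the last sum, note that (25) gives
$$g_\lambda^{(i)}\lesssim N\quad(i\le j-2),\qquad g_\lambda^{(j-1)}\lesssim\lambda^{1/2}N,$$
and the same for $g^*$. Let $n'$ of the indices $j_1,\dots,j_n$ equal $j-1$. Then $n'\le2$ and $j_0+n'/2\le j-\frac12$. By (25) again, the product has $[s]$-norm at most
$$CN^nN_{j_0+s+n'/2}\le CN^{n+1}.$$

Since $s<1$, we also have $\|\lambda^{-1}g^{(j)}\|_{[s]}\lesssim\|a^{(j)}\|_{[s]}$, and likewise with stars. The summations defining $a$ and $E$ are bounded in $\|\cdot\|_{[s]}$. Hence (20) and (26) imply
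$$\|a^{(j)}\|_{[s]}\le C_K\varepsilon\|a^{(j)}\|_{[s]}+C_{K,M,\kappa}(N+N^\kappa).$$
We absorb the first term, with $\varepsilon$ independent of $\kappa$. Induction on $m$ gives $N_{\kappa-1}\le C\mathcal E_\kappa(0)^{1/2}$, with $C$ as in the theorem.

Apply the same bounds to the second inequality in (20), using (22) and $\lambda a_\lambda^{*(0)}\lesssim M$. No absorption is needed now, and we obtain
$$\sum_{|\alpha|\le\kappa-1}\sum_\lambda\|P_\lambda\partial\Gamma^\alpha Y\|_{L^\infty L^2}^2\le C\mathcal E_\kappa(0).\tag{27}$$
This is uniform in $\tau$. Hence $\tau^*=\infty$, and assertions 1 and 2 follow.

### Step 3. Scattering

All the estimates now hold on $I=[0,\infty)$. Fix $\lambda$. By Lemmas 3 and 8, $U_\lambda$ is asymptotic in energy to a free wave $U_\lambda^+$ of frequency $\lambda$. In particular, $\|\partial U_\lambda(t)\|_\infty\to0$.

Since $W_\lambda\in L^2L^2$, the map $t\mapsto\partial Y_\lambda(t)\in L^2$ is uniformly continuous. By (14), so is $t\mapsto\{A\wedge T\partial Y_\lambda\}$. The latter lies in $L^qL^2$ by Lemma 5, so it tends to zero in $L^2$, and hence in $L^\infty$. Formula (18) therefore gives, for $p=2$ and $p=\infty$,
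$$\|(\partial Y_\lambda-e(G,D)\partial U_\lambda)(t)\|_p\le\Phi_\lambda\lambda^{-1}\|\partial G(t)\|_\infty\|\partial Y_\lambda(t)\|_p+o(1).\tag{28}$$

Let $x=\limsup_{t\to\infty}\|\partial Y_\lambda(t)\|_\infty$, taken coefficientwise. By (28) and (14), $x\le\Phi_\lambda b_\lambda x$. The constant term of $\Phi_\lambda b_\lambda$ is less than $1$. A nonzero coefficient of $x$ of lowest degree would contradict this inequality, so $x=0$.

This holds for every $\lambda$. Dominated convergence then gives $\|G(t)-\mathrm{Id}\|_\infty+\|\partial G(t)\|_\infty\to0$. By (28) with $p=2$,
$$\|\partial(Y_\lambda-e(\mathrm{Id},D)U_\lambda^+)(t)\|_2\to0 .$$
Finally, (27) allows us to sum over $\lambda$. Taking the coefficient of $z^\alpha$ proves assertion 3.

For unweighted data, the proof is the same with only the three translation variables in $z$. ∎
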